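\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ngo}{\mathfrak{n}}
\newcommand{\qg}{\mathfrak{q}}
\newcommand{\vg}{\mathfrak{v}}
\newcommand{\rg}{\mathfrak{r}}
\newcommand{\zg}{\mathfrak{z}}
\newcommand{\ig}{\mathfrak{i}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Quasi-isometric Einstein solvmanifolds are isometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
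We prove that a homogeneous Einstein manifold of negative scalar curvature is
determined, up to scaling, by its quasi-isometry class. Since Einstein solvmanifolds
are standard, this reduces to showing that quasi-isometric solvable Lie groups of
Iwasawa type are isomorphic, which we do in every rank. We prove the same for purely
real Heintze groups, and so settle the conjectured quasi-isometric classification of
homogeneous manifolds of negative curvature. The isomorphism is produced by averaging
over a compact space of bi-Lipschitz maps.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Homogeneous Einstein manifolds of negative scalar curvature now have a complete
structure theory. C. B\"ohm and R. Lafuente \cite{BL1,BL2} proved that each of them is
a {\it solvmanifold}, that is, a simply connected solvable Lie group with a left
invariant metric. J. Lauret \cite{L} proved that Einstein solvmanifolds are standard,
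and J. Heber \cite{H} described the standard ones. These spaces occur in continuous
families, and they form a large extension of the class of symmetric spaces of
noncompact type.

A basic feature of symmetric spaces, which goes back to the work of G. D. Mostow
\cite{M}, is that they can be recognized from their large scale geometry alone. One is
thus led to the following question.

\begin{quote}
Is a noncompact homogeneous Einstein manifold determined by its quasi-isometry class?
\end{quote}

The goal of this paper is to answer it, with no assumption on the rank or on the
sectional curvature.

\begin{thmA}
Two homogeneous Einstein manifolds with $\Ric=-g$ are isometric as soon as they are
quasi-isometric.
\end{thmA}

By the results just quoted, this is a problem about the underlying groups. Consider a
semidirect product $S=N\rtimes A$, where $N$ is a nontrivial simply connected nilpotent
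Lie group and $A\simeq\RR^r$. Assume that $A$ acts on the Lie algebra $\ngo$ of $N$ by
derivations with real eigenvalues, and that some $H\in A$ has only positive eigenvalues.
If $r=1$, then $S$ is called a {\it purely real Heintze group}; Jordan blocks are
allowed. If $r$ is arbitrary and the action of $A$ is faithful and diagonalizable, we
say that $S$ is of {\it Iwasawa type}.

\begin{thmB}
Let $S$ and $S'$ be either
\begin{itemize}
\item[(i)] two purely real Heintze groups, or
\item[(ii)] two groups of Iwasawa type.
\end{itemize}
If $S$ and $S'$ are quasi-isometric, then they are isomorphic.
\end{thmB}

Every homogeneous manifold of negative sectional curvature is quasi-isometric to a
purely real Heintze group (see \cite{Hz,C}). Part (i) therefore classifies these
manifolds up to quasi-isometry. It is a well-known conjecture, for which we refer to
Y. Cornulier's survey \cite{C} and to \cite{KLN}.

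The proof of part (i) is given in Section \ref{av}. By earlier work, the quasi-isometry
can be replaced with a bi-Lipschitz map $N\to N'$. Such a map need not be differentiable
in any sense: on $\RR^2$ with unequal dilation exponents it can be a shear by a
Weierstrass function. So we do not try to differentiate it. We translate it and dilate
it in all possible ways, and choose an invariant probability measure on the resulting
compact space of maps. A random map into a nilpotent group has in general no
multiplicative mean value, because of the commutator terms. The key fact is that for
our maps these terms are absent: all the randomness is confined to an {\it abelian}
normal subgroup of $N'$ (Proposition \ref{main}). The barycenter is then a homomorphism,
and it is the desired isomorphism.

In Section \ref{hr} we use an invariant measure once more to prove part (ii). We show
that a suitable limit of translates of the quasi-isometry sends cosets of $A$ close to
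cosets of $A'$ and splits as a product. On each factor of rank at least two, it induces
a map to which Section \ref{av} applies. Theorem A is deduced in Section \ref{eins}.

Part (i) was previously proved by P. Pansu \cite{P} when both groups are of Carnot type,
by M. Carrasco Piaggio \cite{CP} when one of them is, and by X. Xie \cite{X} when the
nilradicals are abelian. Carrasco Piaggio and E. Sequeira \cite{CS} showed that the
characteristic polynomial of the derivation is an invariant up to scaling, and dealt
with Heisenberg nilradicals. Further invariants and low-dimensional cases can be found
in \cite{KLN}. We rely on \cite{P,CP} through Theorem \ref{red} below. For Iwasawa
subgroups of semisimple groups, part (ii) is contained in \cite{M,P,KL,EF}. As far as we
know, Theorem A was open even in rank one.

Several of our tools have been used before. Invariant measures on spaces of
quasi-isometries of amenable groups, and the associated unitary cocycles, come from
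Y. Shalom \cite{S}. T. Austin \cite{A} averaged cocycles between nilpotent groups to
compare their associated graded groups. Lemma \ref{flats} is a Morse lemma of the kind
proved in \cite{M,LS}, and the use of coarse intersections of flats in Lemma \ref{rays}
follows \cite{M}. We finally mention that Cornulier's more general conjecture, that
quasi-isometric completely solvable groups are isomorphic, is not proved here. Our
method needs a contracting automorphism and says nothing about nilpotent groups with
their Riemannian metrics.

\section{Averaging bi-Lipschitz maps}\label{av}

In this section, $N$ and $N'$ are simply connected nilpotent Lie groups and $A$ is a
real vector space acting on both by automorphisms. We write $a(x)$ for the action of
$a\in A$ on the groups and on their Lie algebras. All finite-dimensional representations
of $A$ will be {\it real split}: each $a$ acts as $e^{D_a}$, where $D_a$ has real
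eigenvalues. Such representations are triangularizable.

We assume that there is an $H\in A$ such that $D_H$ has only positive eigenvalues on
$\ngo$ and on $\ngo'$. The eigenvalues of $D_H$ in a representation will be called its
{\it exponents}. The generalized eigenspaces of $D_H$ define a grading of $\ngo$, and
$\Ad(n)-1$ strictly raises exponents for any $n\in N$. The same holds for $N'$.

\begin{definition}\label{bil}
A bijection $f:N\to N'$ is {\it $A$-bi-Lipschitz} if for each compact $K\subset N$ there
is a compact $K'\subset N'$ such that
$$
x^{-1}y\in a(K)\quad\Longrightarrow\quad f(x)^{-1}f(y)\in a(K'),
\qquad\forall x,y\in N,\; a\in A,
$$
and $f^{-1}$ has the analogous property.
\end{definition}

By taking $a=-tH$ with $t\to\infty$, we see that such an $f$ is a homeomorphism. The
main result of this section is the following.

\begin{theorem}\label{iso}
If there is an $A$-bi-Lipschitz map $N\to N'$, then there is an $A$-equivariant Lie
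group isomorphism $N\to N'$.
\end{theorem}

We start with two observations. Let $E$ be a real split representation, $\mathcal H$ a
Hilbert space and $v\in E\otimes\mathcal H$. Then $e^{tD_a}v$ is a finite sum of terms
$t^je^{kt}v_{jk}$ with $k\in\RR$. Hence:
\begin{itemize}
\item[(F1)] if the $A$-orbit of $v$ is bounded, then $v$ is fixed by $A$;
\item[(F2)] if $v\ne0$ and all exponents of $E$ are $\geq k$, then
$\|e^{tD_H}v\|\geq ce^{kt}$ for some $c>0$ and all large $t$.
\end{itemize}

Let $S=N\rtimes A$ act continuously on the right on a compact metric space $\Omega$.
Since $S$ is solvable, there is an ergodic invariant probability measure $\mu$. We
denote by $(\pi(g)\psi)(\omega)=\psi(\omega\cdot g)$ the corresponding unitary
representation.

\begin{lemma}\label{const}
Let $\sigma$ be a real split representation of $A$ on $E$. If $\psi\in L^2(\Omega,E)$
satisfies $\sigma(a)\pi(a)\psi=\psi$ for all $a\in A$, then $\psi$ is constant.
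\end{lemma}

\begin{proof}
We have $\|\sigma(a)\psi\|=\|\psi\|$ for all $a$. By (F1), $\psi$ is fixed by
$\sigma(A)$, and so by $\pi(A)$. We now use Mautner's argument: for $n\in N$,
$$
\|\pi(n)\psi-\psi\|=\|\pi((-tH)(n))\psi-\psi\|\longrightarrow0
\qquad\mbox{as }t\to\infty.
$$
Thus $\psi$ is $S$-invariant, and it is constant by ergodicity.
\end{proof}

The next lemma says that a self-similar cocycle of mean zero cannot vary along
directions of small exponent, nor along the ideal they generate.

\begin{lemma}\label{vanish}
Let $\rho$ be a finite-dimensional representation of $S$ on $E$, real split on $A$,
whose exponents are all $\geq k>0$. Let $b:N\to L^2(\Omega,E)$ be a continuous map such
that each $b(n)$ has mean zero and
$$
b(nm)=b(n)+\rho(n)\pi(n)b(m),\qquad b(a(n))=\rho(a)\pi(a)b(n).
$$
Let $P\subset\ngo$ be an $A$-invariant subspace with all exponents $\leq k$. Let $I$ be
the connected normal subgroup of $N$ whose Lie algebra $\ig$ is the ideal generated by
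$P$, and assume that $\rho(I)=1$. Then $b(u)=0$ and $\pi(u)b(n)=b(n)$ for all $u\in I$,
$n\in N$.
\end{lemma}

\begin{proof}
The second assertion follows from the first one, since then
$$
\pi(u)b(n)=b(un)=b(n\cdot n^{-1}un)=b(n).
$$
We use induction on $\dim P$. Choose an $A$-invariant hyperplane $P_0\subset P$, with
corresponding subgroup $I_0$. By induction, $b$ descends to $N/I_0$ and takes values in
the $I_0$-invariant functions. Passing to this quotient, we can assume that $P=\RR X$,
where $a(X)=e^{\lambda(a)}X$ and $0<\lambda(H)\leq k$.

Put $\beta(t)=b(\exp tX)$, so that $\beta(s+t)=\beta(s)+\pi(\exp sX)\beta(t)$. By the
mean ergodic theorem, $\beta(t)/t$ converges in $L^2$ to some $\beta_\infty$ as
$t\to\infty$. We also have
\begin{equation}\label{scal}
\beta(e^{\lambda(a)}t)=\rho(a)\pi(a)\beta(t).
\end{equation}
Hence $e^{-\lambda(a)}\rho(a)\pi(a)\beta_\infty=\beta_\infty$, and $\beta_\infty$ is
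constant by Lemma \ref{const}. Its mean is zero, so $\|\beta(t)\|=o(t)$. If
$\beta(t)\ne0$ for some $t>0$, then (\ref{scal}) and (F2) give
$$
\|\beta(e^{s\lambda(H)}t)\|\geq ce^{ks}\geq ce^{s\lambda(H)}
$$
for large $s$, a contradiction. Thus $\beta=0$.

It follows that, for each $n\in N$,
$$
b(n\exp(tX)n^{-1})=b(n)+\rho(n)\pi(n\exp tX)b(n^{-1})
$$
is bounded in $t$. The vectors $\Ad(n)X$ span $\ig$; choose a basis $X_1,\dots,X_p$
among them. Every element of $I$ is a product of a bounded number of elements of the
lines $\exp\RR X_j$. Indeed, if $I$ is $s$-step nilpotent, then
$\exp(t[X_{j_1},[\dots,X_{j_s}]])$ is the iterated group commutator of
$\exp tX_{j_1},\exp X_{j_2},\dots,\exp X_{j_s}$. This proves the claim for the last term
of the lower central series, and one concludes by induction on $s$.

Since $\rho(I)=1$, the function $\|b\|$ is subadditive on $I$, and so it is bounded on
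$I$. But $I$ is $A$-invariant and $\|b((tH)(u))\|=\|\rho(tH)b(u)\|$. By (F2), $b(u)=0$
for all $u\in I$.
\end{proof}

Let us now fix an $A$-bi-Lipschitz map $f$, which we can assume satisfies $f(e)=e$. The
group $S$ acts on the right on the maps $\omega:N\to N'$ with $\omega(e)=e$ by
$$
(\omega\cdot n)(x)=\omega(n)^{-1}\omega(nx),\qquad
(\omega\cdot a)(x)=(-a)(\omega(a(x))).
$$
In other words,
\begin{equation}\label{coc}
\omega(nm)=\omega(n)\,(\omega\cdot n)(m),\qquad \omega(a(n))=a((\omega\cdot a)(n)).
\end{equation}
All maps in the orbit of $f$ satisfy Definition \ref{bil} with the same compact sets.
They and their inverses are therefore equicontinuous and locally uniformly bounded. So
the closure of the orbit, for uniform convergence on compact sets, is compact and
consists of $A$-bi-Lipschitz maps.

We take as $\Omega$ a minimal nonempty closed invariant subset of this closure, with an
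ergodic invariant probability measure $\mu$. Every orbit in $\Omega$ is dense and $\mu$
has full support. In particular, an identity between continuous functions on $\Omega$
which holds almost everywhere holds everywhere.

\begin{lemma}\label{onto}
Let $p:N'\to N'/[N',N']$ be the projection. Then
$$
\varphi_0(n)=\int_\Omega p(\omega(n))\,d\mu(\omega)
$$
defines a surjective $A$-equivariant homomorphism $\varphi_0:N\to N'/[N',N']$.
\end{lemma}

\begin{proof}
By (\ref{coc}), $\varphi_0$ is a continuous equivariant homomorphism. If it is not onto,
then there is a nonzero homomorphism $y:N'\to\RR$ such that
$y\circ a=e^{\lambda(a)}y$ for some $\lambda\in A^*$, and such that
$b(n)(\omega):=y(\omega(n))$ has mean zero for all $n$. Put $k=\lambda(H)>0$, and let
$P$ be the sum of the generalized eigenspaces in $\ngo$ with exponents $\leq k$. By
Lemma \ref{vanish}, each function $y\circ\omega$ factors through $N/I$.

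Fix $\omega$. Choose $Y\in\ngo'$ in the generalized eigenspace of exponent $k$ with
$y(\exp Y)=1$, and consider the curve $\gamma(s)=\omega^{-1}(\exp sY)$. Choose
$k<k_1<k_2$ such that all exponents of $\ngo/\ig$ are $>k_2$. If $|s|=e^{-k_1t}\leq1$,
then $(tH)(\exp sY)$ lies in a fixed compact set. By Definition \ref{bil}, there is a
compact $K\subset N$ such that
$$
\gamma(s_0)^{-1}\gamma(s_0+s)\in(-tH)(K),\qquad\forall s_0\in\RR.
$$
The image of this element in $N/I$ has size $O(e^{-k_2t})=o(|s|)$. So $\gamma$ is
constant modulo $I$, which contradicts $y(\omega(\gamma(s)))=s$.
\end{proof}

\begin{proposition}\label{main}
Let $Q=N'/J$, where $J\subset[N',N']$ is a connected $A$-invariant normal subgroup of
$N'$, and regard each $\omega\in\Omega$ as a map to $Q$. Then there are an abelian
$A$-invariant ideal $\vg$ of the Lie algebra $\qg$ of $Q$ and a surjective
$A$-equivariant homomorphism $\varphi:N\to Q$ such that, for all $\omega$ and $n$,
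$$
\omega(n)=\exp(\xi_\omega(n))\,\varphi(n),\qquad \xi_\omega(n)\in\vg,\qquad
\int_\Omega\xi_\omega(n)\,d\mu(\omega)=0.
$$
\end{proposition}

\begin{proof}
We use induction on $\dim[Q,Q]$. For abelian $Q$ this is Lemma \ref{onto}. Otherwise,
choose a central $A$-invariant line $\zg\subset[\qg,\qg]$ and put $Z=\exp\zg$. Let
$\overline{\vg}$, $\overline{\varphi}$, $\xi$ be the data given by the statement for
$Q/Z$. By (\ref{coc}),
\begin{equation}\label{xi}
\xi_\omega(nm)=\xi_\omega(n)+\Ad(\overline{\varphi}(n))\xi_{\omega\cdot n}(m),\qquad
\xi_\omega(a(n))=a(\xi_{\omega\cdot a}(n)).
\end{equation}
Since $\overline{\varphi}$ is onto, the span of all the $\xi_\omega(n)$ is an
$A$-invariant ideal. We can thus assume that it equals $\overline{\vg}$. As the means
vanish, $\overline{\vg}$ is also spanned by the differences
$\xi_\omega(n)-\xi_{\omega'}(n)$.

Let $\vg\subset\qg$ be the preimage of $\overline{\vg}$ and let $\rg$ be the center of
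$\vg$. These are $A$-invariant ideals of $\qg$, and
$[\vg,\vg]\subset\zg\subset\rg$. Put $V=\exp\vg$ and $R=\exp\rg$. The main point is to
prove that $\vg$ is abelian. Assume that $E:=\vg/\rg\ne0$.

Let $k$ be the smallest exponent of $E$. Let $P$ be the space of all $X$ in the
generalized eigenspace of $\ngo$ of exponent $k$ such that
$d\overline{\varphi}(X)\in\overline{\vg}$. Since $\overline{\varphi}$ is onto and
equivariant,
\begin{equation}\label{notin}
d\overline{\varphi}(P)\not\subset\rg/\zg.
\end{equation}
Let $\ig$ and $I$ be as in Lemma \ref{vanish}. Then
$d\overline{\varphi}(\ig)\subset\overline{\vg}$, which is abelian, so $I$ acts trivially
on $E$. By (\ref{xi}), Lemma \ref{vanish} applies to $\xi$ modulo $\rg$. It gives, for
all $\omega\in\Omega$, $u\in I$ and $n\in N$, that $\omega(u)\in V$ and
\begin{equation}\label{modR}
\omega(u)\equiv\overline{\varphi}(u),\qquad (\omega\cdot u)(n)\equiv\omega(n)
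\qquad\mbox{modulo }R.
\end{equation}

For each $I$-invariant probability measure $\nu$ on $\Omega$ we define
$$
\theta_\nu:\ig\longrightarrow\vg,\qquad
\theta_\nu(U)=\int_\Omega\log\omega(\exp U)\,d\nu(\omega).
$$
For $u,v\in I$ we have
$$
\log\omega(uv)=\log\omega(u)+\log(\omega\cdot u)(v)
+\tfrac12[\log\omega(u),\log(\omega\cdot u)(v)].
$$
The bracket depends only on the classes of its entries modulo $\rg$, and by
(\ref{modR}) these do not depend on $\omega$. By integrating we obtain that
$\exp U\mapsto\exp\theta_\nu(U)$ is a continuous homomorphism $I\to V$. Hence
$\theta_\nu$ is linear, and $\theta_\nu\equiv d\overline{\varphi}$ modulo $\rg$.

Since $I$ is normal in $S$, the push-forward $\nu\cdot g$ is again $I$-invariant for any
$g\in S$. By (\ref{coc}), $\theta_{\nu\cdot a}=(-a)\circ\theta_\nu\circ a$. The set of
all the $\theta_\nu$ is bounded in $\Hom(\ig,\vg)$, because $\Omega$ is compact. It
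follows from (F1) that every $\theta_\nu$ commutes with $A$, and so
$\theta_{\nu\cdot a}=\theta_\nu$.

Assume now that $\nu$ is supported on the closure of one orbit $\omega_0\cdot I$. Such a
measure exists for each $\omega_0$, as $I$ is nilpotent. Fix $n\in N$ and put
$q=\omega_0(n)$. By (\ref{modR}), on this orbit closure we can write
$\omega(n)=q\,r(\omega)$, where $r$ is continuous with values in $R$. Let $u\in I$ and
$u'=nun^{-1}$. If we expand $\omega(nu)=\omega(u'n)$ using (\ref{coc}), we get
$$
(\omega\cdot n)(u)=r(\omega)^{-1}\,\bigl(q^{-1}\omega(u')q\bigr)\,r(\omega\cdot u').
$$
Since $R$ is central in $V$, this says that
$$
\log(\omega\cdot n)(u)=\Ad(q)^{-1}\log\omega(u')+\log r(\omega\cdot u')-\log r(\omega).
$$
The last two terms cancel upon integration with respect to $\nu$, and thus
\begin{equation}\label{inter}
\Ad(\omega_0(n))\circ\theta_{\nu\cdot n}=\theta_\nu\circ\Ad(n).
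\end{equation}
The maps $\theta_\nu$ and $\theta_{\nu\cdot n}$ preserve exponents, while
$\Ad(\omega_0(n))-1$ and $\Ad(n)-1$ strictly raise them. The part of (\ref{inter}) which
preserves exponents is therefore $\theta_{\nu\cdot n}=\theta_\nu$.

The measure $\nu\cdot g$ is supported on the closure of $(\omega_0\cdot g)\cdot I$, so
all this applies to it as well. We conclude that $\theta:=\theta_{\nu\cdot g}$ does not
depend on $g\in S$, and that
$$
\Ad(\omega(n))\circ\theta=\theta\circ\Ad(n),\qquad\forall n\in N,
$$
for every $\omega$ in the $S$-orbit of $\omega_0$. This orbit is dense, so the identity
holds for all $\omega\in\Omega$. Its right hand side does not involve $\omega$. Hence
every element $\omega(n)\omega'(n)^{-1}$ centralizes $\theta(\ig)$, and so does its
logarithm. These logarithms span $\vg$ modulo $\zg$. Thus $\theta(\ig)\subset\rg$, which
contradicts (\ref{notin}). We have proved that $\vg$ is abelian.

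For each $n$, all the $\omega(n)$ lie in a single coset $Vq_n$. Let
$$
\varphi(n)=\exp\Bigl(\int_\Omega\log(\omega(n)q_n^{-1})\,d\mu(\omega)\Bigr)q_n
$$
be their barycenter, which does not depend on the choice of $q_n$. If
$\omega(n)=\exp(v_\omega)q_n$ and $\omega(m)=\exp(w_\omega)q_m$, then
$$
\omega(nm)=\exp\bigl(v_\omega+\Ad(q_n)w_{\omega\cdot n}\bigr)q_nq_m.
$$
By the invariance of $\mu$, the continuous map $\varphi$ is a homomorphism, and it is
$A$-equivariant by (\ref{coc}). It equals $\overline{\varphi}$ modulo $Z$, and so it is
onto since $Z\subset[Q,Q]$. The remaining assertions hold by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Proposition \ref{main} with $J$ trivial gives a surjective equivariant homomorphism
$N\to N'$. The two groups are simply connected, and they have the same dimension since
they are homeomorphic. So this homomorphism is an isomorphism.
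\end{proof}

To apply this to Heintze groups we need the following known reduction. It rests on the
work of Pansu \cite{P} and Carrasco Piaggio \cite{CP}, and it is stated in this form in
\cite{KLN}.

\begin{theorem}\cite{P,CP,KLN}\label{red}
Let $N\rtimes_D\RR$ and $N'\rtimes_{D'}\RR$ be quasi-isometric purely real Heintze
groups. After multiplying $D$ and $D'$ by positive constants, there is a bi-Lipschitz
homeomorphism $(N,d)\to(N',d')$. Here $d$ and $d'$ are left invariant distances inducing
the manifold topologies, which are multiplied by $e^t$ under $e^{tD}$ and $e^{tD'}$,
respectively.
\end{theorem}

\begin{proof}[Proof of Theorem {\rm B, (i)}]
Closed balls for $d$ and $d'$ are compact, so the map given by Theorem \ref{red} is
$\RR$-bi-Lipschitz in the sense of Definition \ref{bil}. By Theorem \ref{iso}, some
isomorphism $N\to N'$ intertwines $D$ and $D'$. It extends to an isomorphism of the
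semidirect products.
\end{proof}

\section{Groups of Iwasawa type}\label{hr}

Let $S=N\rtimes A$ be of Iwasawa type, with $r=\dim A$. We have a decomposition
$\ngo=\bigoplus\ngo_\lambda$ into weight spaces, where the weights $\lambda$ span $A^*$
and satisfy $\lambda(H)>0$. We use a left invariant metric for which $A$ and all the
$\ngo_\lambda$ are mutually orthogonal. The projection $h:S\to A$, $h(na)=a$, is then
$1$-Lipschitz. The cosets $nA$ will be called {\it flats}. If $x$ is within distance $D$
of $nA$, then it is within $2D$ of $n\,h(x)$.

We write $u\asymp v$ if $C^{-1}u-C\leq v\leq Cu+C$ for a uniform constant $C$. For
$n=\exp\sum X_\lambda$, we let $\supp n=\{\lambda:X_\lambda\ne0\}$.

\begin{lemma}\label{retr}
For $n=\exp\sum X_\lambda$ and $a\in A$ we have
\begin{equation}\label{dist}
d(a,nA)\asymp\max\bigl(\{0\}\cup\{\log|X_\lambda|-\lambda(a):\lambda\in\supp n\}\bigr).
\end{equation}
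Moreover, there are constants $c,C>0$ and a Lipschitz map $\Pi:S\to A$ such that
$d(x,\Pi(x))\leq C(d(x,A)+1)$ for all $x$. Where $d(x,A)\geq C$, the map $\Pi$ is smooth
and $\|\Lambda^rd\Pi_x\|\leq Ce^{-c\,d(x,A)}$.
\end{lemma}

\begin{proof}
Write $x=am$ with $a\in A$, $m\in N$. If $|\log m|\leq1$, put $\tau(x)=0$. Otherwise,
let $\tau(x)>0$ be the unique $t$ such that $m_t:=(-tH)(m)$ satisfies $|\log m_t|=1$.
Define $\Pi(x)=a+\tau(x)H$.

Let us differentiate $\tau$ along left invariant vector fields, where $\tau=t>0$. A
vector $Y\in\ngo$ moves $m_t$ in the direction $(-tH)(Y)$, so
$d\tau(Y)=O(e^{-ct}|Y|)$. A vector $Y\in A$ moves $m_t$ along the curve $(-sY)(m_t)$, so
$d\tau(Y)=O(|Y|)$ and $d\tau(H)=-1$. Thus $\tau$ and $\Pi$ are Lipschitz, $d\Pi(H)=0$,
and $d\Pi=O(e^{-c\tau})$ on $\ngo$. Take a basis of the Lie algebra of $S$ which is
adapted to $A\oplus\ngo$ and contains $H$. Any $r$ of its vectors include either $H$ or
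a vector of $\ngo$. Hence $\|\Lambda^rd\Pi\|=O(e^{-c\tau})$.

Since $\tau$ is Lipschitz and vanishes on $A$, we have $\tau(x)\leq Cd(x,A)$. The path
from $e$ to $m$ through the points $\tau(x)H$ and $m\cdot\tau(x)H$ shows that
\begin{equation}\label{upper}
d(x,A)\leq d(e,m)\leq2|H|\tau(x)+C.
\end{equation}
So $d(x,A)\asymp\tau(x)\asymp\log(1+|\log m|)$. This gives the assertions on $\Pi$, and
also (\ref{dist}) by taking $x=n^{-1}a$.
\end{proof}

From now on, $S'=N'\rtimes A'$ is a second group of Iwasawa type which is
quasi-isometric to $S$. Both groups are contractible and homogeneous, so any
quasi-isometry between them lies at bounded distance from a Lipschitz map. For a large
constant $L$, let $\Omega$ be the set of all $L$-Lipschitz maps $F:S\to S'$ with
$F(e)=e$ for which there is an $L$-Lipschitz map $F^*:S'\to S$ such that $F^*F$ and
$FF^*$ move points by at most $L$. This set is nonempty and compact, and $S$ acts on it
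by $(F\cdot g)(x)=F(g)^{-1}F(gx)$.

We fix an ergodic invariant probability measure $\mu$ and denote its support by
$\Omega_0$. Write $F(x)=m_F(x)h_F(x)$, with $m_F(x)\in N'$ and $h_F(x)\in A'$. Then
$h_F(gx)=h_F(g)+h_{F\cdot g}(x)$. If $a,b\in A$ and $b$ stays in a bounded set, then
\begin{equation}\label{incr}
m_F(a)^{-1}m_F(a+b)\in h_F(a)(K)
\end{equation}
for a fixed compact set $K\subset N'$.

\begin{lemma}\label{drift}
The linear map $\chi:A\to A'$ given by $\chi(a)=\int h_F(a)\,d\mu(F)$ is an isomorphism,
and $h_F(a)=\chi(a)+o(|a|)$ for almost every $F$.
\end{lemma}

\begin{proof}
For each $a$, the limit of $h_F(ta)/t$ as $t\to\infty$ exists almost everywhere, by
Birkhoff's theorem. It is $A$-invariant, since
$|h_{F\cdot b}(ta)-h_F(ta)|\leq2L|b|$. By Lemma \ref{const} it equals $\chi(a)$. The
second assertion follows by taking a countable dense set of directions, as $h_F$ is
Lipschitz.

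Assume that $\chi(a)=0$ with $a\ne0$. By (\ref{incr}), $m_F(ta)$ is a product of $O(t)$
elements whose logarithms have norm at most $e^{o(t)}$. Since $N'$ is nilpotent,
$|\log m_F(ta)|\leq e^{o(t)}$. Then (\ref{upper}) gives $d(e,F(ta))=o(t)$, which is
impossible for a quasi-isometry. So $\chi$ is injective. By exchanging the roles of $S$
and $S'$ we get $\dim A=\dim A'$.
\end{proof}

We identify $A'$ with $A$ by means of $\chi$.

\begin{lemma}\label{flats}
There is a constant $D$ such that, for all $F\in\Omega_0$ and $g\in S$, the set $F(gA)$
lies within Hausdorff distance $D$ of a flat of $S'$.
\end{lemma}

\begin{proof}
For fixed $D$, the condition for $g=e$ is closed in $F$, and $\Omega_0$ is invariant. It
is therefore enough to treat $g=e$ and almost every $F$.

Let $H'\in A$ be positive on the weights of $S'$. By (\ref{incr}) and Lemma \ref{drift},
$m_F(a-tH')$ converges as $t\to\infty$ to some $n_F\in N'$ which does not depend on $a$.
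Moreover, $n_{F\cdot a}A=F(a)^{-1}n_FA$. Consider the measurable function
$w(F)=d(e,n_FA)$, and put
$$
u(a):=w(F\cdot a)=d(F(a),n_FA).
$$
This function of $a$ is $L$-Lipschitz. For each $a$, Birkhoff's theorem applied to the
bounded function $w(F\cdot a)-w(F)$ shows that $u(ta)/t$ converges almost everywhere.
The limit is zero by Poincar\'e recurrence. As in Lemma \ref{drift}, we obtain
$u(a)=o(|a|)$ for almost every $F$.

Let $\Pi$ be the map of Lemma \ref{retr} for $S'$, and define
$$
\Psi:A\longrightarrow A,\qquad
\Psi(a)=h\Bigl(F^*\bigl(n_F\,\Pi(n_F^{-1}F(a))\bigr)\Bigr).
$$
Then $|\Psi(a)-a|\leq C(u(a)+1)=o(|a|)$, and so $\Psi$ is onto by Brouwer's theorem. By
Lemma \ref{retr} and the area formula,
$$
\vol\Psi(B)\leq C\int_Be^{-cu(a)}\,da
$$
for every Borel set $B\subset A$. Fix $a_0\in A$, and let $B$ be the preimage under
$\Psi$ of the unit ball centered at $a_0$. For $a\in B$ we have
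$|a-a_0|\leq C(u(a)+1)+1$ and $u(a_0)\leq u(a)+L|a-a_0|$. Thus
$u(a_0)+|a-a_0|\leq C_1(u(a)+1)$ on $B$, and the volume of the unit ball is at most
$$
C_2\int_Ae^{-c_1(u(a_0)+|a-a_0|)}\,da=C_3\,e^{-c_1u(a_0)}.
$$
All constants are independent of $F$ and $a_0$, so $u$ is uniformly bounded. It follows
that $F(a)$ is uniformly close to $n_Fh_F(a)$. Finally, $h_F:A\to A$ is onto by Lemma
\ref{drift} and Brouwer's theorem, so every point of $n_FA$ is uniformly close to
$F(A)$.
\end{proof}

In what follows, we call $F\in\Omega_0$ {\it generic} if $h_F(a)=a+o(|a|)$. For
$F\in\Omega_0$ and $n\in N$, we choose $n_F,n'\in N'$ such that $F(A)$ and $F(nA)$ lie
within Hausdorff distance $D$ of $n_FA$ and $n_Fn'A$, respectively. Note that $n_F$
stays in a compact set, since $F(e)=e$.

\begin{lemma}\label{rays}
The weights of $S$ and those of $S'$ generate the same set of rays in $A^*$. If $F$ is
generic, then:
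\begin{itemize}
\item[(i)] $\supp n$ and $\supp n'$ generate the same convex cone, for any $n\in N$;
\item[(ii)] $|\lambda(h_F(a))-\lambda(h_F(b))|\leq C$ whenever $\lambda$ is a weight and
$\lambda(a)=\lambda(b)$, where $C$ does not depend on $F$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $F$ is a quasi-isometry, Lemma \ref{flats} gives
\begin{equation}\label{star}
d(a,nA)\asymp d(F(a),F(nA))\asymp d(h_F(a),n'A).
\end{equation}
We evaluate this at $ta$, use (\ref{dist}) and let $t\to\infty$. We obtain that all
elements of $\supp n$ are $\geq0$ at $a$ if and only if all elements of $\supp n'$ are.
Part (i) follows by duality.

If $n=\exp X$ with $0\ne X\in\ngo_\lambda$, then by (i) the set $\supp n'$ is nonempty
and consists of positive multiples of $\lambda$. So each ray of $S$ is a ray of $S'$. By
symmetry the two groups have the same number of rays, and hence the same rays.

For such an $n$, put $s=\log|X|$, which can be any real number. By (\ref{dist}) and
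(\ref{star}), there is an $s'\in\RR$ such that
$$
\max\{0,s-\lambda(a)\}\asymp\max\{0,s'-\lambda(h_F(a))\},\qquad\forall a\in A.
$$
Let $\lambda(a)=s$. Then $\lambda(h_F(a))\geq s'-C$. At the point $a-t_0H$, with $t_0$ a
large uniform constant, the left hand side is so large that the right hand side must be
positive. As $h_F$ is Lipschitz, $\lambda(h_F(a))\leq s'+C$ after enlarging $C$. This
proves (ii).
\end{proof}

Choose a decomposition $A^*=U_1\oplus\dots\oplus U_l$ into as many nonzero subspaces as
possible, subject to the condition that every weight lies in some $U_j$. Let
$A=A_1\oplus\dots\oplus A_l$ be the dual decomposition, and let
$\ngo_j=\bigoplus_{\lambda\in U_j}\ngo_\lambda$. The sum of two weights from different
$U_j$ is not a weight. Using Lemma \ref{rays}, we therefore have
$$
S=S_1\times\dots\times S_l,\qquad S'=S'_1\times\dots\times S'_l,
$$
where $S_j=N_j\rtimes A_j$ and $S'_j=N'_j\rtimes A_j$ are of Iwasawa type.

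\begin{lemma}\label{height}
For all $F\in\Omega_0$, $n\in N_j$, $a\in A_j$ and every weight $\lambda$, we have
$$
|\lambda(h_F(na))-\lambda(a)|\leq C,
$$
except possibly when $\lambda\in U_j$ and $\dim U_j=1$.
\end{lemma}

\begin{proof}
We first take $n=e$. The inequality is closed in $F$, so we can assume that $F$ is
generic. By Lemma \ref{rays}, (ii), for each weight $\lambda$ we have
$\lambda\circ h_F=f_\lambda\circ\lambda+O(1)$ on $A$, where
$$
f_\lambda(s)=\lambda\bigl(h_F(sH/\lambda(H))\bigr)=s+o(|s|),\qquad f_\lambda(0)=0.
$$
If $\lambda\notin U_j$, then $\lambda(a)=0$ and we are done.

Let $\lambda\in U_j$ with $\dim U_j\geq2$. By the maximality of the decomposition,
$\lambda$ lies in the span of the weights which are not proportional to it. So
$\lambda=\sum_{i=1}^pc_i\lambda_i$, where $p\geq2$, the weights $\lambda_i$ are linearly
independent and all $c_i\ne0$. Then
$$
f_\lambda\Bigl(\sum c_is_i\Bigr)=\sum c_if_{\lambda_i}(s_i)+O(1),
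\qquad\forall s_1,\dots,s_p\in\RR.
$$
By letting only $s_1$ and $s_2$ vary, we get
$|f_\lambda(s+t)-f_\lambda(s)-f_\lambda(t)|\leq C$ for all $s,t$. Thus
$|f_\lambda(2^is)/2^i-f_\lambda(s)|\leq C$ for all $i\geq0$, and in the limit
$|f_\lambda(s)-s|\leq C$. This settles the case $n=e$.

For a general $n\in N_j$, choose $b\in A_j$ such that $d(nb,b)\leq1$; a large multiple
of the $A_j$-component of $H$ will do. Then
$$
h_F(na)=h_F(nb)-h_{F\cdot n}(b)+h_{F\cdot n}(a)
=h_F(b)-h_{F\cdot n}(b)+h_{F\cdot n}(a)+O(1),
$$
and it suffices to apply the case $n=e$ to $F$ and to $F\cdot n$.
\end{proof}

We can now complete the proof of Theorem B.

\begin{proof}[Proof of Theorem {\rm B, (ii)}]
Let $F$ be generic, $n\in N_j$ and $a\in A_j$. The point $F(na)$ is within $2D$ of
$n_Fn'h_F(na)$. Here $n_F$ is bounded, and $n'\in N'_j$ by Lemma \ref{rays}, (i). The
$A_i$-component of $h_F(na)$ is bounded for $i\ne j$, by Lemma \ref{height}. Hence, for
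$i\ne j$, the $S'_i$-component of $F$ is uniformly bounded on $S_j$.

This is a closed condition, so it holds for all $F\in\Omega_0$. Fix one such $F$ and
apply the bound to all the $F\cdot g$, $g\in S$. We obtain that $F$ lies at bounded
distance from the product of the maps $F_j:S_j\to S'_j$, where $F_j$ is the
$S'_j$-component of $F|_{S_j}$. Each $F_j$ is therefore a quasi-isometry.

If $\dim A_j=1$, then $S_j\simeq S'_j$ by part (i) of the theorem. Assume that
$\dim A_j\geq2$. By Lemmas \ref{flats} and \ref{height}, there is a map $f:N_j\to N'_j$
such that $F_j(na)$ is uniformly close to $f(n)a$, for all $n\in N_j$ and $a\in A_j$.
Thus
$$
d\bigl(e,(-a)(f(n)^{-1}f(m))\bigr)=d(f(n)a,f(m)a)\asymp d(na,ma)
=d\bigl(e,(-a)(n^{-1}m)\bigr).
$$
This gives both implications in Definition \ref{bil}. The $A_j$-component $H_j$ of $H$
is positive on the weights of both $S_j$ and $S'_j$. By taking $a=-tH_j$ with
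$t\to\infty$, we see that $f$ is continuous and injective.

The map $f$ is also onto. Indeed, let $y\in N'_j$. Since $F_j$ is coarsely onto, there
are $n_t\in N_j$ such that $f(n_t)\cdot(-tH_j)$ is uniformly close to $y\cdot(-tH_j)$.
Then $f(n_t)\to y$ as $t\to\infty$. The estimate above with $a=0$ shows that $n_t$ stays
bounded, and any of its limit points is mapped to $y$.

So $f$ is $A_j$-bi-Lipschitz, and $S_j\simeq S'_j$ by Theorem \ref{iso}. It follows that
$S\simeq S'$.
\end{proof}

\section{Einstein solvmanifolds}\label{eins}

We now apply Theorem B to the question raised in Section \ref{intro}. Recall that a
solvmanifold with Lie algebra $\mathfrak{s}$ is {\it standard} if the orthogonal
complement $\mathfrak{a}$ of $\ngo=[\mathfrak{s},\mathfrak{s}]$ is abelian. We shall use
the following results.
\begin{itemize}
\item[(a)] A homogeneous Einstein manifold of negative scalar curvature is isometric to
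an Einstein solvmanifold \cite{BL1,BL2}.
\item[(b)] Einstein solvmanifolds are standard \cite{L}.
\item[(c)] A standard Einstein solvmanifold of negative scalar curvature is isometric to
one in which every nonzero element of $\mathfrak{a}$ acts on $\ngo$ as a nonzero
symmetric operator, and some element acts as a positive definite one \cite{H}.
\item[(d)] A simply connected solvable Lie group carries at most one standard Einstein
left invariant metric, up to isometry and scaling \cite[Theorem E]{H}.
\end{itemize}

\begin{proof}[Proof of Theorem {\rm A}]
By (a), (b) and (c), the two manifolds are isometric to Einstein solvmanifolds $S$ and
$S'$ whose groups are of Iwasawa type, since commuting symmetric operators are
simultaneously diagonalizable. These groups are quasi-isometric, and hence isomorphic by
Theorem B, (ii). We can thus regard the two metrics as left invariant Einstein metrics
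on the same group. They are standard by (b), and so they are isometric up to scaling by
(d). The scaling factor is $1$ because the Einstein constants agree.
\end{proof}

\begin{remark}
Theorem A concerns the manifolds and not the maps. A quasi-isometry between Einstein
solvmanifolds need not lie at bounded distance from an isometry, as the real hyperbolic
spaces already show. What the theorem says is that the moduli space of Einstein
solvmanifolds with $\Ric=-g$ injects into the set of quasi-isometry classes.
\end{remark}

\end{document}
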